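\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sw}{\mathsf w}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Jac}{Jac}

\title{Exponential equidistribution for dissipative random diffeomorphisms}
\author{Claude}
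\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study independent random compositions of $C^1$ diffeomorphisms of a closed manifold whose derivatives have uniform gaps on average. Nothing is assumed about volume or about the signs of the Lyapunov exponents. If the maps have no common invariant measure, we prove that there are finitely many ergodic stationary measures and that, up to a period, the walk equidistributes exponentially fast, uniformly in the starting point. If the walk is uniformly expanding on average, we allow invariant measures and prove an effective theorem of Bourgain--Furman--Lindenstrauss--Mozes type. On surfaces this covers every walk that is uniformly expanding in the future and in the past, however dissipative. Both results follow from a Lasota--Yorke inequality on $W^{s,p}$ with $p$ large and $sp$ near the dimension.
\end{abstract}

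\maketitle

\section{Introduction}

A random walk by diffeomorphisms of a closed manifold always has stationary measures. One wants to know how many there are, whether the walk started at a given point converges to them, and how fast. These questions are well understood for contracting walks and for many walks on homogeneous spaces. Recent work has settled the first two for a large class of nonlinear walks that almost preserve volume. Here we address all three, with no restriction on the amount of dissipation.

\subsection{Motivation and main results}

Let $A=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $B=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ act on $\TT^2$. By \cite{BFLM,BQ}, the Lebesgue measure is the only non-atomic stationary measure of the walk they generate. Brown, Lee, Obata and Ruan \cite{BLOR} showed that small dissipative $C^2$ perturbations still have a unique non-atomic stationary measure, and that it is absolutely continuous. They proved that infinite orbits equidistribute in Ces\`aro average, and asked whether the average can be removed. B\'enard and Zhang \cite{BZ} removed it, without a rate. A first consequence of our results is the following.

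\begin{cor}\label{cor:AB}
Let $(f,g)$ be sufficiently $C^1$-close to $(A,B)$, and suppose that $f$ and $g$ have no common invariant probability measure. Then $\mu=\frac12(\delta_f+\delta_g)$ has a unique stationary measure $\nu$, and there are $C>0$, $\theta<1$ such that $\dist(\mu^{*n}*\delta_x,\nu)\le C\theta^n$ for all $x\in\TT^2$ and $n\ge0$.
\end{cor}

Here $\dist$ is the $1$-Wasserstein distance. There is no Diophantine condition on $x$, in contrast with the linear case.

Our main results are not perturbative. Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. Let $\mu$ be a compactly supported probability measure on $\Diff^1(M)$, for instance a finitely supported one. For $\omega=(f_1,f_2,\dots)$ with law $\PP=\mu^{\mathbb N}$, put $f^n_\omega=f_n\circ\dots\circ f_1$. Orbits are orbits of the semigroup generated by $\supp\mu$, and a measure is \emph{invariant} if every $f\in\supp\mu$ preserves it.

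Following \cite{BLOR}, $\mu$ is \emph{uniformly expanding on average in the future} (UEF) if for some $N$ we have $\EE\log|Df_\omega^N(x)v|>0$ for all unit tangent vectors $(x,v)$. It is UEP if its image $\mu^{-1}$ under $f\mapsto f^{-1}$ is UEF.

Given an isomorphism $T$ of Euclidean spaces and a full flag $V=(V_1\subset\dots\subset V_d)$, let $a_i(T,V)$ be the norm of the induced map $V_i/V_{i-1}\to TV_i/TV_{i-1}$. We say that $\mu$ has \emph{uniform gaps} (UG) if, for some $N$,
\[
\EE\log\frac{a_i(Df^N_\omega(x),V)}{a_{i+1}(Df^N_\omega(x),V)}>0
\quad\text{for all $x\in M$, all flags $V$ in $T_xM$ and all $i<d$.}
\]
This is an open condition, implied by the $b$-gap conditions of \cite{BZ} for $1\le b<d$. It only involves the projective action of the derivative. In particular, the Lyapunov exponents may be positive, negative or zero, and their signs may depend on the stationary measure.

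\begin{ltheorem}\label{thm:A}
Suppose that $\mu$ has UG and has no invariant probability measure. Then there are probability measures $\nu_1,\dots,\nu_k$ with disjoint supports, a permutation $\sigma$ with $\mu*\nu_i=\nu_{\sigma(i)}$, H\"older functions $h_i\ge0$ with $\sum h_i=1$, and constants $C>0$, $\theta<1$ such that
\[
\dist\Big(\mu^{*n}*\delta_x,\ \sum_{i=1}^k h_i(x)\,\nu_{\sigma^n(i)}\Big)\le C\theta^n
\qquad\text{for all }x\in M,\ n\ge0 .
\]
In particular, there are finitely many ergodic stationary measures, namely the averages of the $\nu_i$ over the cycles of $\sigma$.
\end{ltheorem}

When invariant measures exist there can be infinitely many finite orbits, and no rate is uniform in $x$. Under UEF, the only obstruction to fast equidistribution is concentration of mass in a small ball.

\begin{ltheorem}\label{thm:B}
Suppose that $\mu$ has UG and is UEF. There are non-atomic probability measures $\nu_1,\dots,\nu_k$, permuted by $\nu\mapsto\mu*\nu$, and constants $C,c>0$ such that the convex hull $\Delta$ of the $\nu_i$ has the following properties.
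\begin{enumerate}
\item Let $r,\eps\in(0,\frac12]$, and let $m$ be a probability measure with $m(B(y,r))\le\eps$ for all $y$. Then
\[
\dist(\mu^{*n}*m,\Delta)\le C\eps^{c}\qquad\text{for all }n\ge C\log\frac1{r\eps}.
\]
\item Every ergodic stationary measure is either uniform on a finite orbit or the average of the $\nu_i$ over a cycle.
\item If $x$ has an infinite orbit, then $\dist(\mu^{*n}*\delta_x,\Delta)\to0$.
\end{enumerate}
\end{ltheorem}

By (1), any measure satisfying $m(B(y,r))\le Cr^a$ for some $a>0$ approaches $\Delta$ exponentially fast. Near a conservative system, $\Delta$ is a point.

\begin{ltheorem}\label{thm:C}
Let $\cK\subset\Diff^1(M)$ be compact. Let $\mu_0\in\Prob(\cK)$ have UG and be supported on volume preserving maps. For every $\mu\in\Prob(\cK)$ sufficiently weak* close to $\mu_0$, Theorem \ref{thm:B} holds with $\Delta=\{\nu_\mu\}$. Moreover:
\begin{enumerate}
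\item If $\mu$ has no invariant probability measure, then $\sup_x\dist(\mu^{*n}*\delta_x,\nu_\mu)$ decays exponentially.
\item Suppose that $\mu_0^{-1}$ has UG and that the functions $\Jac f^{-1}$, $f\in\cK$, are uniformly Lipschitz. Let $\kappa\in(0,1]$ and let $p$ be large enough. If $\mu$ is close enough to $\mu_0$, depending on $\kappa$ and $p$, then $\nu_\mu$ has a density in $W^{s,p}(M)$ with $sp=d-\kappa$.
\end{enumerate}
\end{ltheorem}

The hypothesis of (1) is open in $\Prob(\cK)$. It is also dense as soon as $\cK$ contains two maps without a common invariant measure, since one may give them a small weight. Item (2) bears on the question in \cite[\S1.2]{BLOR} about the regularity of the density. It comes arbitrarily close to the range $sp>d$, which would give continuity, but we do not prove continuity.

\subsection{The case of surfaces}

In dimension two, UG essentially follows from UEF.

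\begin{prop}\label{prop:surf}
Let $d=2$ and let $\mu$ be UEF. Then $\mu$ has UG, unless both Lyapunov exponents are positive on some finite orbit.
\end{prop}

Such an orbit carries an invariant measure. It also violates UEP, because both exponents of $\mu^{-1}$ are negative on it. Hence:

\begin{cor}\label{cor:surf}
On a closed surface, the conclusion of Theorem \ref{thm:A} holds for every UEF measure without invariant probability measure. The conclusion of Theorem \ref{thm:B} holds for every measure that is UEF and UEP.
\end{cor}

\subsection{Examples}

For area preserving surface maps, UG is the same as UEF. So all of Theorem \ref{thm:C} applies in the setting of \cite[Theorem B]{BLOR}. For an example far from that setting, take Anosov diffeomorphisms $f,g$ of $\TT^2$ with common strictly invariant stable and unstable cone fields, expanded in the past and in the future respectively, and with $E^s_f\ne E^s_g$ everywhere. Every vector enters the unstable cone in bounded time with definite probability. Thus UEF and UG hold, whatever the Jacobians are.

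Neither hypothesis of Theorem \ref{thm:A} can be omitted. The pair $A,B$ has UG and infinitely many finite orbits. The product of a circle action without invariant measure with the trivial action on a circle has no invariant measure and infinitely many ergodic stationary measures.

\subsection{Relation with other works}

Stationary measures of nonlinear walks were classified by Brown and Rodriguez Hertz on surfaces \cite{BRH}, and in higher dimension in \cite{BEFH,BEFH2}. Chung \cite{Chu} and \cite{BLOR} deduced Ces\`aro equidistribution on surfaces. These arguments give no rate. DeWitt, Dolgopyat and Zhang \cite{DD,DDZ} proved spectral gaps on $L^2$ Sobolev spaces of small order for conservative walks, and Ben Ovadia \cite{BO} obtained quasi-compactness for dissipative walks under a different expansion hypothesis. When all exponents are negative, quasi-compactness on H\"older functions is due to Barrientos and Malicet \cite{BM}. For descriptions of UG on surfaces in terms of exponents and invariant line fields, see \cite{BNM}.

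The closest work is \cite{BZ}. It concerns $C^2$ walks near a conservative one, and uses multislicing, which rests on Bourgain's sum-product theorem, to raise the dimension until an $L^2$ spectral gap applies. The uniqueness and qualitative convergence in Theorem \ref{thm:C} are proved there for smoother maps, as is the existence of a density in $H^s$ for some $s>0$. That paper also permits multiple exponents under a pinching condition, which we do not. What is new here is the removal of any closeness to conservative maps, the uniform exponential rate, and the absence of any expansion or contraction hypothesis in Theorem \ref{thm:A}.

Our proof uses neither exponential drift nor sum-product. Composition with a hyperbolic map raises frequencies, and for large $p$ this costs a factor $e^{O(n/p)}$ in $W^{s,p}$. We show that averaging over $\omega$ recovers this cost. At a point where the triangle inequality for the average is not almost an equality, a fixed factor is gained, and it becomes very strong when raised to the power $p$. Points of near equality are sparse: two of them that are brought together by the dynamics would force an oscillating function to be almost translation invariant. This is a Hilbert space valued version of the Erd\H os--Kahane argument for Fourier transforms of self-similar measures \cite{PSS,Ts}, and it is related in spirit to Dolgopyat's method \cite{Do}. The idea of drawing a definite gain from the absence of invariant measures comes from Gorodetski, Kleptsyn and Monakov \cite{GKM}.

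\subsection{Organization of this paper}

Section \ref{s:prelim} recalls standard facts. Section \ref{s:tech} states the main technical result, Theorem \ref{thm:D}, and derives two consequences of UG. The key estimate is in Section \ref{s:shear}. It leads to a Lasota--Yorke inequality in Section \ref{s:LY}. Theorem \ref{thm:D} is proved in Section \ref{s:D}, and the results above in Section \ref{s:main}.

\section{Preliminaries}\label{s:prelim}

\subsection{Random products}

We normalize the volume of $M$ to be $1$. We fix a compact set $\cK\supset\supp\mu$ and $\Lambda\ge2$ with $\|Df^{\pm1}\|\le\Lambda$ on $\cK$. The Markov operator is $Pu=\int u\circ f\,d\mu(f)$. The $\sigma$-algebra $\cF_t$ is generated by $f_1,\dots,f_t$, and $\EE[\,\cdot\mid\cF_t]$ means integration over the later letters. Constants are \emph{locally uniform} if they work for all measures in a weak* neighborhood of $\mu$ in $\Prob(\cK)$. The next lemma is standard; compare \cite{DK} and \cite[\S3]{BLOR}.

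\begin{lem}\label{lem:moment}
Let $\cK$ act continuously on a compact metric space $X$, and let $c_n(\omega,x)$ be a continuous additive cocycle. Suppose $\EE\,c_N(\omega,x)>0$ for some $N$ and all $x$. Then there are locally uniform $\alpha\in(0,1]$ and $\chi,C>0$ with $\EE\,e^{-\alpha c_n(\omega,x)}\le Ce^{-\chi n}$ for all $x,n$.
\end{lem}

\begin{proof}
We have $\EE\,c_N\ge b>0$ and $|c_N|\le b'$. For small $\alpha$, $\EE\,e^{-\alpha c_N}\le1-\alpha b+\alpha^2b'^2\le1-\alpha b/2$. Iterate using independence.
\end{proof}

\subsection{Fractional Sobolev spaces}

For $0<s<1<p<\infty$ and $u\in L^p(M)$, define
\[
de_u(x)=\Big(\int\frac{|u(x)-u(y)|^p}{d(x,y)^{d+sp}}\,dy\Big)dx,\qquad [u]=e_u(M)^{1/p},\qquad\|u\|=\|u\|_p+[u].
\]
The space $W^{s,p}(M)$ consists of the $u$ with $\|u\|<\infty$. Smooth functions are dense in it, it embeds compactly in $L^p$, and it embeds in $C^{s-d/p}$ if $sp>d$. We define $[u]$ in the same way on $\RR^d$. There, for $u\in L^p$,
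\begin{equation}\label{eq:LP}
[u]^p\asymp\sum_{l\in\mathbb Z}2^{lsp}\|\Delta_lu\|_p^p,
\end{equation}
where $\Delta_l$ is the Littlewood--Paley projection to $2^{l-1}\le|\xi|\le2^{l+1}$. See \cite{Tr} for these facts. The \emph{spectrum} of a function is the support of its Fourier transform. Throughout the paper,
\[
|\kappa|\le1,\qquad p>d+2,\qquad s=(d-\kappa)/p,\qquad W=W^{s,p}(M).
\]

\subsection{Two spectral theorems}

Let $Q$ be bounded on $W$ and on $L^p$. Suppose that for some $n$ and $C$,
\begin{equation}\label{eq:LY}
\|Q^nu\|\le\tfrac12\|u\|+C\|u\|_p\qquad(u\in W).
\end{equation}
Hennion's theorem \cite{He} states that the essential spectral radius of $Q$ on $W$ is then less than $1$.

Say that $Q$ has a \emph{simple gap} if its spectrum on $W$ outside some disc of radius less than $1$ consists of one algebraically simple eigenvalue. We use the following case of the Keller--Liverani theorem \cite{KL}. Let $Q,Q_1,Q_2,\dots$ be uniformly bounded on $W$ and on $L^p$, and satisfy \eqref{eq:LY} with the same $n,C$. Suppose that $\|Q_i-Q\|_{W\to L^p}\to0$ and that $Q$ has a simple gap with eigenvalue $1$. Then $Q_i$ has a simple gap for large $i$.

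\section{The main technical theorem and some consequences of UG}\label{s:tech}

\subsection{Statement}

\begin{ltheorem}\label{thm:D}
Suppose that $\mu$ has UG.
\begin{enumerate}
\item If $\mu$ has no invariant probability measure, then $P$ satisfies \eqref{eq:LY} for some $\kappa<0$ and all large $p$.
\item If $\mu$ is UEF, then $P$ satisfies \eqref{eq:LY} for every $\kappa\in(0,1]$ and all $p\ge p_0(\kappa)$, with locally uniform constants.
\end{enumerate}
\end{ltheorem}

We assume UG until the end of Section \ref{s:D}.

\subsection{Triangular form}

Fix $x\in M$, a flag $V$ in $T_xM$ and an orthonormal frame adapted to $V$. Transport the frame along the random orbit by the derivative and the Gram--Schmidt process. The derivative from time $t$ to time $t'\ge t$ becomes an upper triangular matrix
\[
T_{t,t'}=\diag\big(a_1(t,t'),\dots,a_d(t,t')\big)\,U_{t,t'},\qquad U_{t,t'}\text{ unipotent}.
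\]
We omit the first time index when it is $0$. Given $\cF_t$, the process $(T_{t,t+n})_n$ is of the same kind, started from another point and frame. All our estimates are uniform in the point and the frame, so they also hold conditionally on $\cF_t$.

\begin{lem}\label{lem:R}
There are locally uniform $\alpha\in(0,1]$ and $\chi,C>0$ such that
\[
R_*=\sup_{n\ge0}\ \max\Big\{\|U_n\|,\ \|U_n^{-1}\|,\ e^{\chi n}\max_{i<k}\frac{a_k(n)}{a_i(n)}\Big\}
\]
satisfies $\EE R_*^\alpha\le C$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:moment} to the cocycles $\log(a_i/a_k)$, $i<k$, on the flag bundle. For small $\chi$, the sum $S=\sum_ne^{\chi n}\sum_{i<k}a_k(n)/a_i(n)\ge1$ has a bounded moment of some positive order. The matrix $U_{n+1}U_n^{-1}-I$ is strictly upper triangular, with $(i,k)$ entry $(T_{n,n+1})_{ik}\,a_k(n)/a_i(n+1)$. This entry is at most $\Lambda^2a_k(n)/a_i(n)$ in absolute value. A product of $d$ strictly upper triangular matrices vanishes, so $\|U_n\|\le CS^{d-1}$. Finally $\|U_n^{-1}\|\le\|U_n\|^{d-1}$.
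\end{proof}

Until the end of \S\ref{ss:linear}, $\alpha$ and $\chi$ are these constants. All other constants there depend on $\mu$ only through $\Lambda$ and Lemma \ref{lem:R}, and so are locally uniform.

Fix $j<d$. Let $\bar T_{t,t'}$ be the block of $T_{t,t'}$ with indices $j,\dots,d$, which describes the action on the quotient by $V_{j-1}$. Write
\[
\frac{\bar T_{t,t'}}{a_j(t,t')}=\begin{pmatrix}1&\beta_{t,t'}\\0&D_{t,t'}\end{pmatrix},
\]
where $\beta_{t,t'}$ is a row vector. Then $\beta_{t'}=\beta_t+\beta_{t,t'}D_t$ and $D_{t'}=D_{t,t'}D_t$. Also
\begin{equation}\label{eq:betaD}
|\beta_n|\le R_*,\qquad\|D_n\|\le R_*^2e^{-\chi n},\qquad|\beta_n|,\ \|D_n^{\pm1}\|\le\Lambda^{2n}.
\end{equation}
Fix $C_0\ge1$ with $\PP(R_*>C_0)\le1/8$.

\begin{lem}\label{lem:nonconc}
There are $\rho_0>0$ and $\ell_0$ such that, for all $n\ge\ell_0$, $a\in\RR$ and $w\in\RR^{d-j}$,
\[
\PP\big(|\beta_nw-a|\ge\rho_0|w|\big)\ge1/2 .
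\]
\end{lem}

\begin{proof}
Assume $w\neq0$ and put $v=(-a,w)\in\RR^d/V_{j-1}$. Take a flag $V'$ with $V'_{j-1}=V_{j-1}$ and $V'_j/V_{j-1}=\RR v$, and let $R_*'$ be the corresponding variable. Lemma \ref{lem:R} for $V'$ gives $\|\bar T_n\|\le R_*'^2|\bar T_nv|/|v|$. Since $\|\bar T_n\|\ge a_j(n)$, we get
\[
|\beta_nw-a|+|D_nw|\ge|w|/R_*'^2 .
\]
With probability at least $3/4$, both $R_*$ and $R_*'$ are at most $C_0$. For large $n$, \eqref{eq:betaD} then gives the claim with $\rho_0=1/(2C_0^2)$.
\end{proof}

\section{Averages over random shears}\label{s:shear}

\subsection{A norm}

Fix $j<d$ and write $z=(h,y)\in\RR^j\times\RR^{d-j}$. We call $h$ horizontal and $y$ vertical. Let $\cB$ be the space of functions in $L^p(\RR^d)$ whose spectrum is a compact subset of
\[
\{\xi:\ |\xi_i|\le2d\text{ for }i<j,\quad1/4\le|\xi_j|\le4\}.
\]
Such functions are smooth and bounded. Random functions below are always square integrable in $L^p$, and random elements of $\cB$ have their spectra in a common compact set.

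Fix $\psi>0$ on $\RR^j$ with spectrum in $B(0,1/8)$, such that $\psi(v)\asymp(1+|v|)^{-d}$ and $|\nabla\psi|\le C\psi$. To construct it, convolve $(1+|v|^2)^{-d/2}$ with a nonzero nonnegative Schwartz function having spectrum in that ball. Given $K\ge1$, the \emph{window} of $F\in\cB$ at $z$ is
\[
\Theta F(z)\in L^2(\RR^j),\qquad\Theta F(z)(v)=\psi(v/K)\,F(h+v,y).
\]
Let $\tau_bg=g(\cdot+b)$. The bound on $\nabla\psi$ gives, for $|b|\le K$,
\begin{equation}\label{eq:W1}
\|\Theta F(z+(b,0))-\tau_b\Theta F(z)\|_2\le C\frac{|b|}K\|\Theta F(z)\|_2 .
\end{equation}
A window $g$ has spectrum in $\{|\xi_i|\le3d\ (i<j),\ 1/8\le|\xi_j|\le5\}$. By Plancherel's theorem, $\|\tau_bg-g\|_2\le C\min(1,|b|)\|g\|_2$. Hence, for $\gamma\in(0,1]$ and $|b|\le K$,
\begin{equation}\label{eq:W2}
\|\Theta F(z+(b,0))-\Theta F(z)\|_2\le C|b|^\gamma\|\Theta F(z)\|_2 .
\end{equation}
The constants in \eqref{eq:W1} and \eqref{eq:W2} depend only on $d$. Plancherel's theorem also gives
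\begin{equation}\label{eq:W3}
\|\tau_bg-g\|_2\ge\frac{|b_j|}{40}\|g\|_2\qquad\text{if }|b_j|\le\frac1{10}\text{ and }|b_i|\le\frac{|b_j|}{100d^2}\text{ for }i<j,
\end{equation}
because then $|b_j|/20\le|\xi\cdot b|\le1$ on the spectrum of $g$.

Given $\gamma,\delta\in(0,1)$, put
\[
HF(z)=\sup_{0<|w|\le1}\frac{\|\Theta F(z+(0,w))-\Theta F(z)\|_2}{|w|^\gamma},\qquad
\cQ F(z)=\max\{\|\Theta F(z)\|_2,\ \delta HF(z)\}.
\]
Tile $\RR^d$ by translates of $[0,K)^j\times[0,1)^{d-j}$, called \emph{cells}, and set
\[
\|F\|_*^p=\sum_{\text{cells }I}\ \sup_{z\in I}\cQ F(z)^p .
\]

\begin{lem}\label{lem:equiv}
If the vertical frequencies of $F\in\cB$ are bounded by $R\ge1$, then
\[
C^{-1}\|F\|_p\le\|F\|_*\le CR^{\gamma+d/p}\|F\|_p,
\]
where $C$ depends on $d,K,p$.
\end{lem}

\begin{proof}
Windows have bounded spectrum, so $\psi(0)|F(z)|=|\Theta F(z)(0)|\le C\|\Theta F(z)\|_2$. This gives the first inequality. For the second, write $F=F*k$ with $k(h,y)=R^{d-j}k_1(h,Ry)$ and $k_1$ a fixed Schwartz function. By Jensen's inequality,
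\[
|F|^p+|R^{-1}\nabla_yF|^p\le CR^d\,\tilde F,\qquad\tilde F=|F|^p*(1+|\cdot|)^{-d-1}.
\]
The function $\tilde F$ varies by a bounded factor on sets of bounded diameter. Since $\min(1,R|w|)\le(R|w|)^\gamma$, another use of Jensen's inequality gives
\[
\cQ F(z)^p\le CR^{\gamma p+d}\int\psi(v/K)^2\,\tilde F(z+(v,0))\,dv .
\]
The right side varies by a bounded factor on each cell. Sum over the cells.
\end{proof}

\subsection{One block}

The next lemma is the main step of the paper. A single shear $S_\omega$ in its statement typically maps exponentially many cells into one, so composing with it multiplies $\|\cdot\|_*^p$ by an exponential factor. After averaging, almost all of this factor disappears.

\begin{lem}\label{lem:block}
Let $\eta>0$ and $0<\gamma\le\alpha/4$. There is $\delta\in(0,1)$ such that, for every large $L$, there are $K$, $\vartheta>0$ and $p_0$ with the following property. Let $S_\omega(h,y)=(h+B_\omega y,D_Ly)$, where $B_\omega$ is $\cF_L$-measurable, its last row is $\beta_L$, and its other rows form a matrix of norm at most $\vartheta$. Then for $p\ge p_0$ and every $\cF_L$-measurable $F_\omega\in\cB$,
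\[
\|\EE\,F_\omega\circ S_\omega\|_*\le e^{\eta L/p}\big(\EE\|F_\omega\|_*^2\big)^{1/2}.
\]
\end{lem}

\begin{proof}
We first choose $\delta$, then small constants $r,c\in(0,1/2)$, all independent of $L$. After $L$ we choose $K=4\Lambda^{2L}/r$ and $\vartheta\le1$, and finally $p_0$. Note that $\|B_\omega\|\le K$.

Let $F=\EE\,F_\omega\circ S_\omega$. Since $S_\omega$ commutes with horizontal translations,
\begin{equation}\label{eq:mean}
\Theta F(z)=\EE\,\Theta F_\omega(S_\omega z).
\end{equation}
Let $Z$ be a finite set with at most one point in each cell, and put $\mathcal N=(\EE\|F_\omega\|_*^2)^{p/2}$. We must show that $\sum_Z\cQ F^p\le e^{\eta L}\mathcal N$.

Let $Q_\omega(z)$ be the supremum of $\cQ F_\omega$ on $S_\omega z+\{|h|\le K,\ |y|\le\Lambda^{2L}\}$. The points $z$ for which this set meets a given cell form a set of vertical diameter $O(\Lambda^{4L})$ and horizontal diameter $O(K\Lambda^{4L})$. Hence, with $C_1=C_1(d,\Lambda)$,
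\begin{equation}\label{eq:crude}
\sum_{z\in Z}Q_\omega(z)^p\le e^{C_1L}\|F_\omega\|_*^p .
\end{equation}

\emph{Step 1: the H\"older term contracts.} For $|w|\le1$ we have $S_\omega(z+(0,w))=S_\omega z+(B_\omega w,D_Lw)$. Move first vertically and then horizontally. By \eqref{eq:W2}, the window of $F_\omega$ changes by at most
\[
\big(2\delta^{-1}|D_Lw|^\gamma+C|B_\omega w|^\gamma\big)Q_\omega(z).
\]
(If $|D_Lw|>1$, bound both windows in the vertical move by $Q_\omega(z)$.) By \eqref{eq:mean} and the Cauchy--Schwarz inequality,
\[
\delta HF(z)\le\Big(2\big(\EE\|D_L\|^{2\gamma}\big)^{1/2}+C\delta\big(\EE\|B_\omega\|^{2\gamma}\big)^{1/2}\Big)\big(\EE\,Q_\omega(z)^2\big)^{1/2}.
\]
By \eqref{eq:betaD} and Lemma \ref{lem:R}, the first moment tends to $0$ as $L\to\infty$, and the second is bounded independently of $L$. So we can fix $\delta$ such that, for large $L$,
\begin{equation}\label{eq:holder}
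\delta HF(z)\le\tfrac12\big(\EE\,Q_\omega(z)^2\big)^{1/2}.
\end{equation}

\emph{Step 2: points of near equality.} Call $z\in Z$ \emph{tight} if $\EE\,Q_\omega(z)^2<(1+c)\,\cQ F(z)^2$. By Minkowski's inequality in $\ell^{p/2}$ and \eqref{eq:crude},
\begin{equation}\label{eq:loose}
\sum_{z\text{ not tight}}\cQ F(z)^p\le(1+c)^{-p/2}e^{C_1L}\mathcal N\le\mathcal N
\end{equation}
once $p$ is large.

Let $z$ be tight, and put $g_z=\Theta F(z)$ and $g_{z,\omega}=\Theta F_\omega(S_\omega z)$. By \eqref{eq:holder}, $\cQ F(z)=\|g_z\|_2>0$. Define
\[
Y_z(\omega)=\frac{\big(Q_\omega(z)^2-\|g_{z,\omega}\|_2^2\big)+\|g_{z,\omega}-g_z\|_2^2}{\|g_z\|_2^2}.
\]
Both terms in the numerator are nonnegative. As $g_z=\EE g_{z,\omega}$, the numerator has expectation $\EE Q_\omega(z)^2-\|g_z\|_2^2$. Thus $\EE Y_z\le c$. Let $\Omega_z$ be the event that $\EE[Y_z\mid\cF_t]\le\sqrt c$ for all $t\le L$. By Doob's maximal inequality, $\PP(\Omega_z)\ge1-\sqrt c$.

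\emph{Step 3: tight points do not collide.} We claim that $r$ and $c$ can be chosen as follows. Let $z=(h,y)$ and $z'=(h',y')$ be tight, and write $S_\omega(z'-z)=(b(\omega),w(\omega))$. Suppose that
\[
\omega\in\Omega_z\cap\Omega_{z'},\qquad|b(\omega)|\le rK,\qquad|w(\omega)|\le r .
\]
Then $|y'-y|\le1$.

Suppose instead that $|y'-y|>1$. By symmetry and homogeneity, assume $\|g_{z'}\|_2\le\|g_z\|_2=1$. Put $\eps_0=1/(20C_0)$ and $\rho=\rho_0\eps_0\Lambda^{-2}$. Let $\ell\ge\ell_0$ be a large integer, and take $r\le\eps_0\Lambda^{-2\ell-2}$. Along $\omega$, let $w_t=D_t(y'-y)$, and let $t$ be the first time with $|w_t|\le\eps_0$. By \eqref{eq:betaD},
\[
|w_t|\ge\eps_0\Lambda^{-2},\qquad L-t\ge\ell,\qquad|w_0|\le\Lambda^{2L}.
\]
Now keep the first $t$ letters of $\omega$ and resample the others, obtaining $\omega'$. We have
\[
w(\omega')=D_{t,L}(\omega')w_t,\qquad b_j(\omega')=\text{const}+\beta_{t,L}(\omega')w_t .
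\]
The vector formed by the other coordinates of $b(\omega')$ varies by at most $2\vartheta\Lambda^{2L}$. In particular, $|b(\omega')|\le2rK$ always.

Consider the set $\mathcal G$ of those $\omega'$ for which $Y_z,Y_{z'}\le16\sqrt c$ and for which the variable $R_*$ of the process started at time $t$ is at most $C_0$. Its conditional probability is at least $3/4$. For small $c$ and $\omega'\in\mathcal G$ we have
\begin{gather*}
\|g_{z,\omega'}-g_z\|_2\le4c^{1/4},\qquad\|g_{z',\omega'}-g_{z'}\|_2\le4c^{1/4},\qquad Q_{\omega'}(z)\le2,\\
|\beta_{t,L}(\omega')w_t|\le1/20,\qquad|w(\omega')|\le C_0^2e^{-\chi\ell}\le1 .
\end{gather*}
Move from $S_{\omega'}z$ to $S_{\omega'}z'$, first vertically and then horizontally. The definition of $\cQ$ and \eqref{eq:W1} give
\[
\|g_{z'}-\tau_{b(\omega')}g_z\|_2\le8c^{1/4}+2\delta^{-1}(C_0^2e^{-\chi\ell})^\gamma+Cr .
\]
Choose $\ell$, then $r$ and $c$, so that the right side is at most $\rho/100$. Fix $\omega'\in\mathcal G$. By Lemma \ref{lem:nonconc} there is $\omega''\in\mathcal G$ such that $b=b(\omega')-b(\omega'')$ satisfies $\rho\le|b_j|\le1/10$. The last display gives $\|\tau_bg_z-g_z\|_2\le\rho/50$. If $2\vartheta\Lambda^{2L}\le\rho/(100d^2)$, this contradicts \eqref{eq:W3}. The claim follows.

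\emph{Step 4: the sum over tight points.} Cover a cell by $O(r^{-d})$ boxes of horizontal diameter $rK$ and vertical diameter $r$. Fix $\omega$ and one box. Consider the tight points $z$ with $\omega\in\Omega_z$ that $S_\omega$ maps into this box. By Step 3 they have vertical distances at most $1$, and hence horizontal distances at most $2K$. So there are $O(1)$ of them.

Put $\pi_z=1$ on $\Omega_z$ and $\pi_z=e^{C_1L}$ elsewhere. The preceding count and \eqref{eq:crude} give
\[
\sum_{z\text{ tight}}\pi_z(\omega)^{-1}\|g_{z,\omega}\|_2^p\le C_2\|F_\omega\|_*^p,
\]
with $C_2$ independent of $L$ and $p$. For $p\ge2C_1L$,
\[
\big(\EE\,\pi_z^{2/p}\big)^{p/2}\le\big(1+4\sqrt c\,C_1L/p\big)^{p/2}\le e^{2\sqrt c\,C_1L}.
\]
By the Cauchy--Schwarz inequality, $\|g_z\|_2^2\le\EE[\pi_z^{2/p}]\;\EE[\pi_z^{-2/p}\|g_{z,\omega}\|_2^2]$. Minkowski's inequality now yields
\[
\sum_{z\text{ tight}}\cQ F(z)^p\le C_2e^{2\sqrt c\,C_1L}\mathcal N .
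\]
We may assume $2\sqrt c\,C_1\le\eta/2$. Adding \eqref{eq:loose} proves the lemma for large $L$.
\end{proof}

\subsection{Iteration}

\begin{prop}\label{prop:phase}
Let $\eta>0$. There are $L,R_0,p_0$ such that for $p\ge p_0$ there is $C$ with the following property. Let $1\le j\le d$, $R\ge R_0$, $b>0$, and let $n$ be a multiple of $L$. Let $G_\omega\in L^p(\RR^d)$ be $\cF_n$-measurable. Suppose that $G_\omega=0$ unless $\|U_t^{-1}\|\le R$ and $a_j(t)\le Ra_i(t)$ for all $i<j$ and $t\le n$. Suppose also that, on the spectrum of $G_\omega$,
\[
|\xi_i|\le2dR^{-3}b\ \ (i<j),\qquad b/4\le|\xi_j|\le4b,\qquad|(T_n^{\top})^{-1}\xi|\le\frac{2dRb}{a_j(n)} .
\]
Then
\[
\|\EE G_\omega\|_p\le CR^\eta e^{\eta n/p}\Big(\EE\Big[\prod_{k>j}\Big(\frac{a_k(n)}{a_j(n)}\Big)^{2/p}\|G_\omega\|_p^2\Big]\Big)^{1/2}.
\]
\end{prop}

\begin{proof}
The case $j=d$ is trivial. Let $j<d$, and rescale so that $b=1$. Take $\gamma=\min(\alpha/4,\eta/2)$, $p_0\ge2d/\eta$, and an $L$ for which Lemma \ref{lem:block} holds for all $j<d$.

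Let $T^h$ be the upper left $j\times j$ block of $T$, and $T^{hv}$ the upper right block. Put $J=\diag(R^{-3},\dots,R^{-3},1)$ on $\RR^j$, and
\[
\Phi_t=\begin{pmatrix}J(T^h_t)^{-1}&0\\0&a_j(t)^{-1}I\end{pmatrix}T_t,\qquad F_t=\EE[G_\omega\mid\cF_t]\circ\Phi_t^{-1}.
\]
The map $\Phi_t$ acts as $J$ on the horizontal subspace, so $F_t\in\cB$. For $t'=t+L$ we have $F_t=\EE[F_{t'}\circ S\mid\cF_t]$, where
\[
S=\Phi_{t'}\Phi_t^{-1}=\begin{pmatrix}I&B\\0&D_{t,t'}\end{pmatrix},\qquad
B=a_j(t)\,J\,(T^h_t)^{-1}(T^h_{t,t'})^{-1}T^{hv}_{t,t'} .
\]
The last row of $B$ is $\beta_{t,t'}$. If the bounds on $U_t^{-1}$ and $a_j(t)/a_i(t)$ fail, then $F_t=F_{t'}=0$. If they hold, then $\|a_j(t)(T^h_t)^{-1}\|\le R^2$. The other rows of $B$ then have norm at most $\Lambda^{2L}/R$, which is at most $\vartheta$ for large $R_0$. So Lemma \ref{lem:block} applies to each block, and
\[
\|F_0\|_*\le e^{\eta n/p}\big(\EE\|F_n\|_*^2\big)^{1/2}.
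\]
The vertical frequencies of $F_n$ are at most $2dR$. Moreover,
\[
\|F_0\|_p^p=\det J\,\|\EE G_\omega\|_p^p,\qquad\|F_n\|_p^p=\det J\prod_{k>j}\frac{a_k(n)}{a_j(n)}\,\|G_\omega\|_p^p .
\]
Lemma \ref{lem:equiv} completes the proof.
\end{proof}

\section{A Lasota--Yorke inequality}\label{s:LY}

\subsection{The linear estimate}\label{ss:linear}

\begin{theorem}\label{thm:linear}
For every $\eta>0$ there is $p_0$ such that, for $p\ge p_0$ and $|\kappa|\le1$, there is $C$ with
\[
[\,\EE\,u_\omega\circ T_n\,]\le Ce^{\eta n/p}\Big(\EE\big[a_1(n)^{-2\kappa/p}\,[u_\omega]^2\big]\Big)^{1/2}
\]
for all $n\ge1$ and all $\cF_n$-measurable $u_\omega\in W^{s,p}(\RR^d)$.
\end{theorem}

\begin{proof}
In this proof, the constants in $O(\cdot)$ depend only on $d,\Lambda,\alpha,\chi$, while $C$ may also depend on $\eta,p,\kappa$. It suffices to prove the bound with $e^{O(\eta)n/p}$. We take $p\ge1/\eta$.

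\emph{Step 1: one frequency band.} We will show that if $u_\omega$ has spectrum in $\{2^{l-1}\le|\zeta|\le2^{l+1}\}$, then
\begin{equation}\label{eq:band}
2^{l's}\|\EE\Delta_{l'}(u_\omega\circ T_n)\|_p\le Cn^{O(1)}e^{O(\eta)n/p}\,2^{ls}\Big(\EE\big[a_1(n)^{-2\kappa/p}\|u_\omega\|_p^2\big]\Big)^{1/2}.
\end{equation}
The left side vanishes unless $l-l'=O(n)$. To deduce the theorem, apply \eqref{eq:band} to $\Delta_lu_\omega$. For each value of $l-l'$, take the $\ell^p$ norm in $l$, and use Minkowski's inequality and \eqref{eq:LP}.

By dilation we may assume $l'=0$, so $l=O(n)$. The triangle inequality gives \eqref{eq:band} with the factor $Ce^{O(n/p)}$, so we may assume that $n$ is large.

Let $R=e^{C_3n/p}$, with $C_3=O(1)$ to be chosen and $p\ge C_3$. Let $\Gamma$ be the event that
\begin{equation}\label{eq:Gamma}
\|U_{t,t'}^{\pm1}\|\le R,\qquad\frac{a_k(t,t')}{a_i(t,t')}\le Re^{-\chi(t'-t)}\qquad(0\le t\le t'\le n,\ i<k).
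\end{equation}
By Lemma \ref{lem:R}, $\PP(\Gamma^c)\le CnR^{-\alpha}$. By the Cauchy--Schwarz inequality, the contribution of $\Gamma^c$ satisfies \eqref{eq:band} with the factor $C(nR^{-\alpha})^{1/2}e^{O(n/p)}$. We fix $C_3$ so that this is at most $Cn^{1/2}$. We may therefore assume that $u_\omega=0$ off $\Gamma$. As $n$ is large, $R$ exceeds any constant that we need, including $R_0$ and $e^L$ from Proposition \ref{prop:phase}.

\emph{Step 2: decomposing the frequency.} Let $v_\omega=\Delta_0(u_\omega\circ T_n)\circ T_n^{-1}$, so that $\|v_\omega\|_p\le C\|u_\omega\|_p$. Let $b_{\min}$ be the largest power of $2$ that is smaller than $\Lambda^{-2n}/(4dR)$. Decompose $v_\omega$ by a smooth dyadic partition of unity in each of the variables $a_i(n)\zeta_i$. The pieces are indexed by powers of two $b_1,\dots,b_d\ge b_{\min}$. On the spectrum of a piece,
\[
|a_i(n)\zeta_i|\le2b_i,\qquad\text{and}\qquad|a_i(n)\zeta_i|\ge b_i/2\ \text{ if }b_i>b_{\min}.
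\]
The multipliers are products of dilates of fixed bump functions, so they are uniformly bounded on $L^p$. Only $n^{O(1)}$ indices occur. Fix one, and put
\[
b_i(t)=b_i/a_i(t),\qquad\rho(t)=\max_ib_i(t).
\]
These quantities are $\cF_t$-measurable.

A frequency $\zeta$ of the piece corresponds at time $t$ to
\begin{equation}\label{eq:xit}
\xi^t=T_{t,n}^\top\zeta=U_{t,n}^\top\big(a_i(t,n)\zeta_i\big)_{i},\qquad|\xi^t|\le2dR\rho(t).
\end{equation}
Since $|\xi^0|\ge1/2$, a nonzero piece has $\rho(0)\ge1/(4dR)$. Hence an index with $b_i=b_{\min}$ never realizes $\rho(t)$. In particular $\rho(n)\le2^{l+2}$.

Call $t$ \emph{regular} if no ratio $b_k(t)/b_i(t)$, $i<k$, lies in $[R^{-4},R^4]$. The index $j$ with $b_j(t)=\rho(t)$ is then called \emph{dominant}. As $U_{t,n}^\top$ is lower triangular and unipotent, at a regular time we have
\begin{equation}\label{eq:dom}
|\xi^t_i|\le2dR^{-3}b_j(t)\ \ (i<j),\qquad b_j(t)/4\le|\xi^t_j|\le4b_j(t).
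\end{equation}

\emph{Step 3: decomposing time.} By \eqref{eq:Gamma}, between times $t$ and $t'$ the ratio $b_k/b_i$ is multiplied by at least $R^{-1}e^{\chi(t'-t)}$. So the times at which it lies in $[R^{-4},R^4]$ are contained in an interval of length $O(\log R)$. In one step the ratio changes by a factor of at most $\Lambda^2$. So the dominant index is constant on each run of regular times. We can therefore subdivide $[0,n]$ into $O(1)$ intervals of two kinds:
\begin{itemize}
\item \emph{short} intervals, of length $O(\log R)$;
\item \emph{long} intervals, of length divisible by $L$, consisting of regular times with a single dominant index.
\end{itemize}
Choose the subdivision measurably. Together with its labels, it takes $n^{O(1)}$ values. Fix one value. Let $G_n$ be our piece of $v_\omega$ multiplied by the indicator of the event that this value occurs, and set
\[
G_t=\EE[G_n\circ T_{t,n}\mid\cF_t],\qquad X_t=\rho(t)^s\,a_1(t)^{-\kappa/p}\,\|G_t\|_p .
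\]
The function $\EE\Delta_0(u_\omega\circ T_n)$ is the sum of the $n^{O(1)}$ functions $G_0$ obtained in this way.

\emph{Step 4: estimating each interval.} On a short interval $[t,t']$, the triangle inequality gives $X_t\le R^{O(1/p)}\EE[X_{t'}\mid\cF_t]$.

On a long interval $[t,t']$ with index $j$, apply Proposition \ref{prop:phase} conditionally on $\cF_t$, to $G_{t'}\circ T_{t,t'}$ with $b=b_j(t)$. Its hypotheses are $\cF_{t'}$-measurable conditions that hold for $G_n\circ T_{t,n}$ by \eqref{eq:Gamma}, \eqref{eq:xit} and \eqref{eq:dom}. So they pass to the conditional expectation. Write $a_i=a_i(t,t')$. Where $G_{t'}\ne0$ we have $\rho(t)=a_j\rho(t')$ and $\|G_{t'}\circ T_{t,t'}\|_p^p=\|G_{t'}\|_p^p/(a_1\cdots a_d)$. The resulting factor in front of $X_{t'}^p$ is
\[
\frac{a_j^{d-\kappa}a_1^\kappa}{a_1\cdots a_d}\prod_{k>j}\frac{a_k}{a_j}
=\Big(\frac{a_j}{a_1}\Big)^{1-\kappa}\prod_{1<i<j}\frac{a_j}{a_i}\le R^d .
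\]
Thus $X_t\le CR^{\eta+d/p}e^{\eta(t'-t)/p}\,\EE[X_{t'}^2\mid\cF_t]^{1/2}$.

Combining the $O(1)$ intervals gives
\[
X_0\le CR^{O(\eta)}e^{\eta n/p}(\EE X_n^2)^{1/2}=Ce^{O(\eta)n/p}(\EE X_n^2)^{1/2}.
\]
Finally $\rho(0)^{-s}\le CR^{O(1/p)}$ and $\rho(n)^s\le C2^{ls}$. This proves \eqref{eq:band}.
\end{proof}

\subsection{Passing to the manifold}

Theorem \ref{thm:linear} allows $u_\omega$ to depend arbitrarily on $\omega$. The nonlinear part of $f^n_\omega$ can therefore be absorbed into $u_\omega$, which is why $C^1$ regularity suffices.

\begin{prop}\label{prop:weighted}
For every $\eta>0$ there is $p_0$ such that, for $p\ge p_0$ and $|\kappa|\le1$, there is $C$ with the following property. For every $n\ge1$ and every continuous $\sw:\cK^n\times M\to(0,\infty)$ there is $C'$ such that, for all $\cF_n$-measurable $u_\omega\in W$,
\[
[\,\EE\,u_\omega\circ f^n_\omega\,]^p\le Ce^{\eta n}\,\mathcal Z\;\EE\int\sw\big(\omega,(f^n_\omega)^{-1}y\big)\,de_{u_\omega}(y)+C'\,\EE\|u_\omega\|_p^p,
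\]
where
\[
\mathcal Z=\sup_{x,\ |v|=1}\Big(\EE\Big[\big(\sw(\omega,x)\,|Df^n_\omega(x)v|^\kappa\big)^{-\frac2{p-2}}\Big]\Big)^{\frac{p-2}2}.
\]
The constants $p_0,C,C'$ are locally uniform.
\end{prop}

\begin{proof}
Let $\eps>0$ be small in terms of $n$, $\cK$ and $\sw$. Let $\{x_i\}$ be a maximal $\eps$-separated set. The balls $B_i=B(x_i,4\eps)$ have overlap bounded in terms of $d$. Take Lipschitz functions $0\le\chi_i\le1$, equal to $1$ on $B(x_i,2\eps)$ and supported in $B(x_i,3\eps)$. Let $\exp_i$ be the exponential chart at $x_i$. Functions read in this chart are extended by zero.

Put $\bar u=\EE\,u_\omega\circ f^n_\omega$. Separating pairs of points at distance less than $\eps$ from the others, we get
\[
[\bar u]^p\le C\sum_i[(\chi_i\bar u)\circ\exp_i]^p+C'\,\EE\|u_\omega\|_p^p .
\]
Let $T=Df^n_\omega(x_i)$ and $u_{\omega,i}=(\chi_i\cdot u_\omega\circ f^n_\omega)\circ\exp_i\circ\,T^{-1}$. Then $(\chi_i\bar u)\circ\exp_i=\EE\,u_{\omega,i}\circ T$. By Theorem \ref{thm:linear} and H\"older's inequality with exponents $\frac p{p-2}$ and $\frac p2$,
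\[
[(\chi_i\bar u)\circ\exp_i]^p\le Ce^{\eta n}\mathcal Z\;\EE\big[\sw(\omega,x_i)\,[u_{\omega,i}]^p\big].
\]
For small $\eps$, the map $f^n_\omega\circ\exp_i\circ\,T^{-1}$ is $2$-bi-Lipschitz on $T(B(0,4\eps))$, uniformly in $\omega$ and $i$. As $s<1$, the terms coming from the cutoff are controlled by the $L^p$ norm. Hence
\[
[u_{\omega,i}]^p\le C\,e_{u_\omega}(f^n_\omega B_i)+C'\|u_\omega\|_p^p,
\]
with $C$ independent of $n$. For small $\eps$ we also have $\sw(\omega,x_i)\le2\sw(\omega,x)$ for $x\in B_i$. Sum over $i$.
\end{proof}

\section{Proof of Theorem \ref{thm:D}}\label{s:D}

\begin{proof}[Proof of item (2)]
Apply Proposition \ref{prop:weighted} with $\sw=1$ and $u_\omega=u$. By UEF and Lemma \ref{lem:moment}, there are locally uniform $\alpha_1\in(0,1]$ and $\chi_1>0$ with
\begin{equation}\label{eq:UEFmoment}
\EE|Df^n_\omega(x)v|^{-\alpha_1}\le Ce^{-\chi_1n}\qquad(|v|=1).
\end{equation}
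If $2/(p-2)\le\alpha_1$, Jensen's inequality gives $\mathcal Z\le Ce^{-\kappa\chi_1n/\alpha_1}$. With $\eta=\kappa\chi_1/(2\alpha_1)$ we obtain $[P^nu]^p\le Ce^{-\eta n}[u]^p+C'\|u\|_p^p$. Take $n$ large.
\end{proof}

For item (1), the absence of invariant measures provides a useful weight.

\begin{lem}\label{lem:HB}
Suppose that $\mu$ has no invariant probability measure. Then for some $N$ there is a continuous function $c$ on $\supp\mu^{*N}\times M$ such that, for all $x,y\in M$,
\[
\int c(f,x)\,d\mu^{*N}(f)>0,\qquad\int c(f,f^{-1}y)\,d\mu^{*N}(f)<0 .
\]
\end{lem}

\begin{proof}
Suppose that there is no such function for a given $N$. The pairs
\[
\Big(\int c(f,\cdot)\,d\mu^{*N}(f),\ -\int c(f,f^{-1}\cdot)\,d\mu^{*N}(f)\Big)
\]
form a linear subspace of $C(M)^2$ that misses the open cone of pairs of positive functions. By the Hahn--Banach theorem, it is annihilated by a nonzero pair $(m,m')$ of nonnegative measures. This means that $f_*m=m'$ for $\mu^{*N}$-almost every $f$, and hence for every $f\in\supp\mu^{*N}$. Normalize $m$ to be a probability measure.

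Any word of length $t\le N$ in $\supp\mu$ can be completed by one fixed word of length $N-t$. So $m_t=(f^t_\omega)_*m$ does not depend on $\omega$. Each $f\in\supp\mu$ therefore moves $\frac1N\sum_{t<N}m_t$ by at most $2/N$ in total variation. If this happened for every $N$, a limit of these averages would be invariant.
\end{proof}

\begin{proof}[Proof of item (1)]
Replacing $\mu$ by $\mu^{*N}$, which also has UG, we may assume that $N=1$ in Lemma \ref{lem:HB}. Take $\cK=\supp\mu$. After multiplying $c$ by a small positive constant, there is $h>0$ such that, for all $x,y$,
\[
\int e^{-c(f,x)}\,d\mu(f)\le1,\qquad\int e^{c(f,f^{-1}y)}\,d\mu(f)\le e^{-h}.
\]
Let $\sw(\omega,x)=\exp\sum_{t=1}^nc(f_t,f^{t-1}_\omega x)$. Integrating in the order $f_n,\dots,f_1$ gives $\EE\,\sw(\omega,x)^{-1}\le1$. By Jensen's inequality, $\mathcal Z\le\Lambda^{|\kappa|n}$. Integrating in the order $f_1,\dots,f_n$ gives $\EE\,\sw(\omega,(f^n_\omega)^{-1}y)\le e^{-hn}$ for every $y$. Proposition \ref{prop:weighted} with $u_\omega=u$ now gives
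\[
[P^nu]^p\le Ce^{(\eta-h)n}\Lambda^{|\kappa|n}[u]^p+C'\|u\|_p^p .
\]
Choose $\eta=h/3$, then $\kappa\in[-1,0)$ with $\Lambda^{|\kappa|}\le e^{h/3}$, and then $p$ and $n$ large.
\end{proof}

\section{Proof of the other main theorems}\label{s:main}

\subsection{Some preliminary results}

\begin{lem}\label{lem:spec}
Suppose that $P$ satisfies \eqref{eq:LY} on $W$. Then there are $h_1,\dots,h_k\in W$ with $h_i\ge0$ and $\sum h_i=1$, positive bounded functionals $\nu_i$ on $W$ with $\nu_i(h_l)=\delta_{il}$, and a permutation $\sigma$ with $\nu_i\circ P=\nu_{\sigma(i)}$, such that
\begin{equation}\label{eq:spec}
\Big\|P^nu-\sum_i\nu_{\sigma^n(i)}(u)\,h_i\Big\|\le C\theta^n\|u\|
\end{equation}
for some $\theta<1$. On Lipschitz functions, the $\nu_i$ are given by linearly independent probability measures.
\end{lem}

\begin{proof}
By Hennion's theorem, the spectral projection $\Pi$ of $P$ for $\{|\lambda|\ge1\}$ has finite dimensional range $E$, and $\|P^n(I-\Pi)\|\le C\theta^n$. For smooth $u$ we have $\|P^nu\|_p\le\|u\|_\infty$, so \eqref{eq:LY} shows that $P^nu$ is bounded in $W$. By density, $E=\Pi(C^\infty)$. Hence $P|_E$ is power bounded, and so it is diagonalizable with eigenvalues of modulus one. Thus $P^{n_l}\to\Pi$ in norm along some sequence $n_l\to\infty$. It follows that $\Pi$ is positive, $\Pi1=1$, $E\subset L^\infty$, and $P|_E$ has a positive inverse.

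For real $u,v\in E$, the function $\max(u,v)$ lies in $W$, and $\Pi\max(u,v)$ is the least upper bound of $u$ and $v$ in $E$. So the real part of $E$ is a finite dimensional Archimedean vector lattice. Its positive cone is therefore generated by a basis $h_1,\dots,h_k$ (see \cite{Sch}). Since $E\subset L^\infty$, the constant $1$ has positive coordinates in this basis, and we normalize so that $\sum h_i=1$. The map $P|_E$ is an order automorphism fixing $1$, so it permutes the $h_i$. Define $\nu_i$ by $\Pi u=\sum\nu_i(u)h_i$. The remaining claims follow from $\Pi P=P\Pi$, the Riesz representation theorem and the density of smooth functions.
\end{proof}

Suppose that $\mu$ is UEF. By \eqref{eq:UEFmoment} and uniform continuity of the derivatives, there is $N$ such that $\EE\,d(f^N_\omega x,f^N_\omega y)^{-\alpha_1}\le\frac12d(x,y)^{-\alpha_1}$ when $x\ne y$ are close. Iterating, we get the usual two-point estimate: for some $\theta_1<1$,
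\begin{equation}\label{eq:twopoint}
\EE\,d(f^n_\omega x,f^n_\omega y)^{-\alpha_1}\le C\theta_1^n\,d(x,y)^{-\alpha_1}+C\qquad(x\ne y,\ n\ge0).
\end{equation}
The next lemma plays the role of the first phase in \cite{BZ}.

\begin{lem}\label{lem:atoms}
If $\mu$ is UEF and $x$ has an infinite orbit, then the largest mass of an atom of $m_n=\mu^{*n}*\delta_x$ tends to $0$.
\end{lem}

\begin{proof}
Let $s_q(n)$ be the largest $m_n$-measure of a set of $q$ points. Since $m_{n+l}(X)=\EE\,m_n((f^l_\omega)^{-1}X)$, it is nonincreasing in $n$. So the mass of the $q$-th largest atom has a limit $w_q$, and $\sum w_q\le1$.

Suppose that $w_1>0$, and choose $q$ with $w_q>w_{q+1}$. For large $n$, let $X_n$ be the set of the $q$ largest atoms. Any other set of $q$ points has measure at most $s_q(n)-c$, where $c=(w_q-w_{q+1})/2$. Hence $s_q(n+l)\le s_q(n)-c\,\PP(f^l_\omega X_n\ne X_{n+l})$, and
\begin{equation}\label{eq:det}
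\sup_l\PP(f^l_\omega X_n\ne X_{n+l})\to0\qquad(n\to\infty).
\end{equation}

By \eqref{eq:twopoint} there is $r_1>0$ with the following property. For any two distinct points and all large $l$, their images under $f^l_\omega$ are $r_1$-separated with probability at least $1-1/(4q)$. Let $n,n'$ be large, with $X_n\ne X_{n'}$. Then \eqref{eq:det} shows that $X_{n+l}$ and $X_{n'+l}$ are at Hausdorff distance at least $r_1$ for all large $l$. By compactness of the Hausdorff metric, the $X_n$ take only finitely many values.

So there are $X$ and $l\ge1$ with $X_n=X_{n+l}=X$ for infinitely many $n$. By \eqref{eq:det}, every word of length $l$ in $\supp\mu$ preserves $X$. Then $f^t_\omega X$ does not depend on $\omega$ for $t\le l$, and the union of these sets is a finite invariant set. It has positive $m_n$-measure, so it contains $x$. This is a contradiction.
\end{proof}

We also use a standard remark. If a stationary measure has atoms, its atoms of maximal mass form a finite invariant set. So an ergodic stationary measure with an atom is uniform on a finite orbit.

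\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Theorem \ref{thm:D}(1) and Lemma \ref{lem:spec}. Since $\kappa<0$, the space $W$ embeds in a H\"older space, so we may evaluate \eqref{eq:spec} at any point $x$. Lipschitz functions embed in $W$, and the stated bound follows. By density, the measure $\nu_i$ represents the functional $\nu_i$ on all of $W$. As $0\le h_i\le1$ and $\nu_i(h_i)=1$, we have $h_i=1$ on $\supp\nu_i$. Hence the supports are disjoint. Integrating the bound against a stationary measure shows that it is a $\sigma$-invariant convex combination of the $\nu_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Theorem \ref{thm:D}(2) and Lemma \ref{lem:spec} with $\kappa=\alpha_1/4$. A bump function of radius $t$ has norm $O(t^{\kappa/p})$ in $W$, so the $\nu_i$ have no atoms.

Let $m$ be as in (1), and put $m_n=\mu^{*n}*m$. By Jensen's inequality and \eqref{eq:twopoint},
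\[
m_n(B(y,t))^2\le\iint\PP\big(d(f^n_\omega x,f^n_\omega x')\le2t\big)\,dm(x)\,dm(x')\le\eps+Ct^{\alpha_1}\big(\theta_1^nr^{-\alpha_1}+1\big).
\]
So for $n\ge C\log(1/r)$ we have $m_n(B(y,t))\le Ct^{2\kappa}$ for all $y$ and all $t\ge t_0:=\eps^{1/\alpha_1}$.

For $u\in W$, let $u_t(x)$ be the mean of $u$ on $B(x,t)$. Jensen's inequality gives $|u_t(x)-u_{2t}(x)|^p\le Ct^{-\kappa}e_u(B(x,2t))$ for $t\le1$. For $t_0\le t\le1$ it follows that
\[
\int|u_t-u_{2t}|^p\,dm_n\le Ct^{-\kappa}\int m_n(B(y,2t))\,de_u(y)\le Ct^\kappa[u]^p .
\]
Sum over $t=2^it_0$. We find that the positive functional $m'(u)=\int u_{t_0}\,dm_n$ has norm at most $C$ on $W$, and $m'(1)=1$.

Let $\varphi$ be $1$-Lipschitz and vanish somewhere. Then $P^l\varphi$ is $\Lambda^l$-Lipschitz, and \eqref{eq:spec} gives
\[
m_{n+l}(\varphi)=m'(P^l\varphi)+O(t_0\Lambda^l)=\sum_im'(h_i)\,\nu_{\sigma^l(i)}(\varphi)+O(\theta^l+t_0\Lambda^l).
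\]
The numbers $m'(h_i)$ form a probability vector. Taking $l=\lfloor\log(1/t_0)/(2\log\Lambda)\rfloor$ proves (1).

If all atoms of a measure have mass less than $\eps$, then by compactness the hypothesis of (1) holds for some $r$. Hence every non-atomic stationary measure lies in $\Delta$. Its coefficients are $\sigma$-invariant by linear independence, which proves (2). Item (3) follows from (1) and Lemma \ref{lem:atoms} in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For volume preserving maps, $d\log a_1=\sum_i\log(a_1/a_i)$. So $\mu_0$ is UEF, and nearby measures have UG and are UEF.

We first show that $k=1$ in Lemma \ref{lem:spec} for $\mu_0$, for any $\kappa\in(0,1]$. Each $h_i$ is fixed by some power $P^q$. This operator is an average of unitary operators on $L^2$, so $h_i\circ f=h_i$ for $\mu_0^{*q}$-almost every $f$. Then $\Phi\circ h_i\in W$ is fixed by $P^q$ for every Lipschitz function $\Phi$. These functions lie in the finite dimensional space $E$, so $h_i$ takes finitely many values. The indicators of its level sets are of the form $\Phi\circ h_i$, and so belong to $W$. But $sp\ge1$ and $M$ is connected, so an indicator function in $W$ is constant \cite{Br}. Thus $k=1$, and $P_{\mu_0}$ has a simple gap.

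For $u\in L^p$, the map $f\mapsto u\circ f$ is continuous from $\cK$ to $L^p$. The unit ball of $W$ is precompact in $L^p$, so $\|P_\mu-P_{\mu_0}\|_{W\to L^p}\to0$ as $\mu\to\mu_0$. By Theorem \ref{thm:D}(2) and the Keller--Liverani theorem, $P_\mu$ has a simple gap for $\mu$ near $\mu_0$. With $\kappa=\alpha_1/4$, this says that $\Delta$ is a single measure $\nu_\mu$.

In (1), all orbits are infinite, so $\mu^{*n}*\delta_x\to\nu_\mu$ for every $x$. Every measure $\nu_i$ of Theorem \ref{thm:A} therefore equals $\nu_\mu$, and that theorem gives the rate.

For (2), consider the transfer operator $\mathcal L_\mu u=\int\Jac f^{-1}\cdot u\circ f^{-1}\,d\mu(f)$. Let $g^n_\omega$ be the walk driven by $\mu^{-1}$. Then $\mathcal L_\mu^nu=\EE\,(J_\omega u)\circ g^n_\omega$, where $J_\omega=(\Jac g^n_\omega)\circ(g^n_\omega)^{-1}$. For fixed $n$ the functions $J_\omega$ are uniformly Lipschitz, so
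\[
[J_\omega u]^p\le2^p\|J_\omega\|_\infty^p[u]^p+C'\|u\|_p^p .
\]
Also $\EE\|J_\omega\|_\infty^p\to1$ as $\mu\to\mu_0$. Apply Proposition \ref{prop:weighted} to $\mu^{-1}$, as in the proof of Theorem \ref{thm:D}(2). Choosing first $n$ large and then $\mu$ close to $\mu_0$, we obtain \eqref{eq:LY} for $\mathcal L_\mu$ with uniform constants.

The operator $\mathcal L_{\mu_0}$ is the Markov operator of $\mu_0^{-1}$, so it has a simple gap. As before, $\|\mathcal L_\mu-\mathcal L_{\mu_0}\|_{W\to L^p}\to0$, and $\mathcal L_\mu$ has a simple gap for $\mu$ near $\mu_0$. Its leading eigenvalue is $1$ because it preserves integrals. Hence $\mathcal L_\mu^n1$ converges in $W$. By Theorem \ref{thm:B}(1), the limit is the density of $\nu_\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AB}]
The measure $\frac12(\delta_A+\delta_B)$ is UEF \cite[\S1.3]{BLOR} and preserves area, so it has UG. Suppose that a sequence of counterexamples converges to $(A,B)$. Together with the limit, these maps form a compact set $\cK$. This contradicts Theorem \ref{thm:C}(1).
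\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surf}]
Suppose that UG fails. The Krylov--Bogolyubov argument and ergodic decomposition give an ergodic stationary measure on the projective bundle for which the mean of $\log(a_1/a_2)$ is at most $0$. By UEF the mean of $\log a_1$ is positive, and hence so is the mean of $\log a_2$. These means are the two Lyapunov exponents of the projected measure $\nu$ on $M$. It remains to show that $\nu$ has an atom.

Choose $N$ and $c>0$ with $\int\EE\log\|Df^N_\omega(x)^{-1}\|\,d\nu(x)<-2c$. Let $g_i(\omega,x)$ be the logarithm of the norm of the inverse of the derivative from time $iN$ to time $(i+1)N$. Apply the maximal ergodic theorem backwards in time in the natural extension. It gives $b>0$ such that, for every $l$, the event
\[
g_t+\dots+g_{l-1}\le-2c(l-t)\quad\text{for all }0\le t<l
\]
has $\PP\times\nu$-measure at least $b$. By uniform continuity of the derivatives there is $r>0$, independent of $l$, such that on this event
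\[
(f^{lN}_\omega)^{-1}B(f^{lN}_\omega x,r)\subset B(x,re^{-cl}).
\]
Cover $M$ by $n_r$ balls of radius $r/2$. For any probability measure $\nu'$, the points $y$ with $\nu'(B(y,r))<b/(2n_r)$ have total $\nu'$-measure at most $b/2$. Apply this to $\nu'=(f^{lN}_\omega)_*\nu$. For every $l$ we obtain a ball of radius $re^{-cl}$ with $\nu$-measure at least $b/(2n_r)$. So $\nu$ has an atom, and it is carried by a finite orbit.
\end{proof}

\begin{thebibliography}{BEFH26}

\bibitem[BM24]{BM} P.~G. Barrientos and D.~Malicet, Mostly contracting random maps, arXiv:2412.03729.

\bibitem[BNM26]{BNM} P.~G. Barrientos, I.~Nisoli and D.~Malicet, (co)Quasi-irreducible and (co)expanding random maps, arXiv:2608.18372.

\bibitem[BZ26]{BZ} T.~B\'enard and Z.~Zhang, Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime, arXiv:2605.27008.

\bibitem[BO26]{BO} S.~Ben Ovadia, Thermodynamic formalism out of equilibrium, Part II: semi-Ruelle operator, conformal measures, and effective expansion and quasi-compactness, arXiv:2609.12068.

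\bibitem[BQ11]{BQ} Y.~Benoist and J.-F. Quint, Mesures stationnaires et ferm\'es invariants des espaces homog\`enes, \emph{Ann. of Math.} 174 (2011), 1111--1162.

\bibitem[BFLM11]{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes, Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, \emph{J. Amer. Math. Soc.} 24 (2011), 231--280.

\bibitem[Bre02]{Br} H.~Brezis, How to recognize constant functions. Connections with Sobolev spaces, \emph{Russian Math. Surveys} 57 (2002), 693--708.

\bibitem[BEFH25]{BEFH} A.~Brown, A.~Eskin, S.~Filip and F.~Rodriguez Hertz, Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method, arXiv:2502.14042.

\bibitem[BEFH26]{BEFH2} A.~Brown, A.~Eskin, S.~Filip and F.~Rodriguez Hertz, Absolute continuity of invariant measures for random diffeomorphisms, arXiv:2610.22654.

\bibitem[BLOR25]{BLOR} A.~Brown, H.~Lee, D.~Obata and Y.~Ruan, Absolute continuity of stationary measures for random surface dynamics, arXiv preprint, October 2025.

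\bibitem[BH17]{BRH} A.~Brown and F.~Rodriguez Hertz, Measure rigidity for random dynamics on surfaces and related skew products, \emph{J. Amer. Math. Soc.} 30 (2017), 1055--1132.

\bibitem[Chu20]{Chu} P.~N. Chung, Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces, arXiv:2006.03166.

\bibitem[DD25]{DD} J.~DeWitt and D.~Dolgopyat, Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.

\bibitem[DDZ26]{DDZ} J.~DeWitt, D.~Dolgopyat and Z.~Zhang, Ergodicity of (co)expanding on average random dynamical systems, arXiv:2605.21199.

\bibitem[Dol98]{Do} D.~Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998), 357--390.

\bibitem[DK07]{DK} D.~Dolgopyat and R.~Krikorian, On simultaneous linearization of diffeomorphisms of the sphere, \emph{Duke Math. J.} 136 (2007), 475--505.

\bibitem[GKM22]{GKM} A.~Gorodetski, V.~Kleptsyn and G.~Monakov, H\"older regularity of stationary measures, arXiv:2209.12342.

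\bibitem[Hen93]{He} H.~Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens, \emph{Proc. Amer. Math. Soc.} 118 (1993), 627--634.

\bibitem[KL99]{KL} G.~Keller and C.~Liverani, Stability of the spectrum for transfer operators, \emph{Ann. Scuola Norm. Sup. Pisa} 28 (1999), 141--152.

\bibitem[PSS00]{PSS} Y.~Peres, W.~Schlag and B.~Solomyak, Sixty years of Bernoulli convolutions, in \emph{Fractal Geometry and Stochastics II}, Birkh\"auser, 2000, 39--65.

\bibitem[Sch74]{Sch} H.~H. Schaefer, \emph{Banach Lattices and Positive Operators}, Springer, 1974.

\bibitem[Tri83]{Tr} H.~Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, 1983.

\bibitem[Tsu15]{Ts} M.~Tsujii, On the Fourier transforms of self-similar measures, \emph{Dyn. Syst.} 30 (2015), 468--484.

\end{thebibliography}
\end{document}
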